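# The optimal error of private linear queries is a Cheeger constant

Claude

*Autonomous unpublished manuscript*

## Abstract

Ghazi, Kumar and Manurangsi, and independently Dagan and Kur, showed that the union bound can be avoided when privately answering $k$ worst-case queries. We determine the optimal error, up to universal constants, for **every** workload of linear queries, in **every** norm, under both pure and approximate differential privacy, on large datasets. The answer is an anisotropic Cheeger constant of the unit ball of the error norm. Earlier general characterizations lost logarithmic factors.

We also show that any $(\varepsilon,\delta)$-private additive noise for a universe of size $N$ is within total variation distance $8N\delta/\gamma$ of a purely $(\varepsilon+\gamma)$-private noise. Applications include the bounded-error question of Ghazi, Kumar and Manurangsi, tight bounds for counting queries and for many running counters, and an open problem on moment tensors.

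## 1. Introduction

### Setting

A workload is a nonzero matrix $A\in\mathbb R^{k\times N}$ with columns $a_1,\dots,a_N$. A dataset is a histogram $x\in\mathbb Z_{\ge0}^N$. Two datasets are neighbors if they differ by adding or removing one record. A mechanism $M$ is $(\varepsilon,\delta)$-DP if $\Pr[M(x)\in E]\le e^\varepsilon\Pr[M(x')\in E]+\delta$ for all neighbors $x,x'$ and all events $E$. The case $\delta=0$ is *pure* DP.

Fix any norm $\|\cdot\|$ on $\mathbb R^k$, with unit ball $B$, and define
$$\mathrm{opt}_{\varepsilon,\delta}(n)=\inf_{M\ (\varepsilon,\delta)\text{-DP}}\ \sup_{\|x\|_1\le n}\mathbb E\|M(x)-Ax\|,\qquad \mathrm{opt}_{\varepsilon,\delta}=\mathrm{opt}_{\varepsilon,\delta}(\infty).$$
Throughout,
$$K=\operatorname{conv}\{\pm a_i\},\qquad \Delta=\max_i\|a_i\|,\qquad \ell=\log(\varepsilon/\delta),$$
with $\ell=\infty$ if $\delta=0$. The symbols $\lesssim$ and $\asymp$ hide universal constants.

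A noise distribution $P$ is *$(\varepsilon,\delta)$-private for* $S\subset\mathbb R^k$ if $P(E\pm v)\le e^\varepsilon P(E)+\delta$ for all Borel $E$ and all $v\in S$. Adding such noise privatizes any function, linear or not, whose changes between neighbors lie in $S$.

### Previous results

For $k$ arbitrary queries of sensitivity one, the optimal $\ell_\infty$ error has order $\sqrt{k\log(1/\delta)}/\varepsilon$ in the usual range of $\delta$. The lower bound is from [SU16] and the upper bound from [GKM21, DK22]. Dagan and Kur achieve this error with probability one when $\log(1/\delta)\le k/\mathrm{polylog}\,k$. The paper [GKM21] asks whether that is possible for every $\delta$.

For a given workload, the optimum was known only up to logarithmic factors, and in $\ell_p$ norms. See [HT10, BDKT12] for pure DP and [NTZ13, ENU20, NT24] for approximate DP. In $\ell_\infty$, for example, the known lower bounds reach at most order $\gamma_2(A)/\varepsilon$, where $\gamma_2$ is the factorization norm. The general upper bound is larger by $\sqrt{\log k\,\log(1/\delta)}$. So this theory cannot decide whether a union bound is necessary. Even for prefix sums, that question was settled only in 2026 [BDL26, HL26].

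The gap between pure and approximate DP for linear queries was known to be at most polylogarithmic in $k$ and $N$ [NTZ13]. Generic conversion to pure DP by post-processing needs $\delta$ exponentially small in the dimension [LWMW25]. Fitzsimons [Fit26] and Zou [Zou26] recently purified private multiplicative weights. Zou's method uses a pointwise curvature bound on log-likelihoods, which Gaussian noise also satisfies.

### New results

For a symmetric compact convex set $L$, let $h_L(\theta)=\max_{v\in L}\langle v,\theta\rangle$ and
$$\mathrm{Ch}(L)=\inf_f\frac{\int h_L(\nabla f)}{\int f}.$$
The infimum is over nonzero Lipschitz functions $f\ge0$ vanishing outside $B$. This is the Cheeger constant of $B$ with perimeter measured by $L$. By the coarea formula, it is the infimum of the growth rate $\frac{d}{dt}\log\operatorname{vol}(E+tL)|_{t=0}$ over smooth sets $E\subset B$.

For $\tau\in[0,1]$ and a probability vector $\mu$ on $[N]$, put
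$$K_\tau(\mu)=\{Ay:\ \|y\|_1\le1,\ \tau|y_i|\le\mu_i\text{ for all }i\},\qquad H_\tau=\sup_\mu\mathrm{Ch}(K_\tau(\mu)).$$
In particular $H_0=\mathrm{Ch}(K)$.

**Theorem 1 (characterization).** There is a universal $C_0$ such that for every workload, every norm, $0<\varepsilon\le1$, $0\le\delta\le\varepsilon/400$ and $C_0N/\varepsilon\le n\le\infty$,
$$\mathrm{opt}_{\varepsilon,\delta}(n)\asymp \frac{H_{\delta/\varepsilon}}{\varepsilon}.$$
For $\delta>0$, the least error that can be guaranteed with probability one on all datasets is $\asymp(H_{\delta/\varepsilon}+\Delta\ell)/\varepsilon$. Both upper bounds are attained by additive noise that is private for all of $K$.

**Theorem 2 (purification).** Let $P$ be $(\varepsilon,\delta)$-private for $\{a_1,\dots,a_N\}$, and let $\gamma>0$. There is a distribution $P'$ that is $(\varepsilon+\gamma,0)$-private for the same vectors and satisfies $d_{\rm TV}(P,P')\le 8N\delta/\gamma$.

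Theorem 2 assumes nothing about the shape of $P$, and the dimension does not appear in it.

**Corollary 3.** For every workload and norm, $0<\varepsilon\le 1$ and $0<\delta\le\varepsilon/400$,
$$\mathrm{opt}_{\varepsilon,0}\lesssim\Big(1+\frac{\log N}{\log(\varepsilon/\delta)}\Big)\,\mathrm{opt}_{\varepsilon,\delta}.$$

Thus, once $\delta/\varepsilon$ is polynomially small in $N$, approximate DP gains only a constant factor over pure DP on large datasets.

The next theorem evaluates the optimum in concrete cases.

**Theorem 4 (applications).** Let $0<\varepsilon\le1$ and $0\le\delta\le\varepsilon/400$. In (a)–(d), error is measured in $\ell_\infty$.

**(a) Bounded error.** For $\delta>0$, the optimal probability-one error for $k$ nonadaptive queries of sensitivity one is $\asymp(\sqrt{k\ell}+\ell)/\varepsilon$.

**(b) Counting queries.** For $N\ge2k^2$,
$$\sup_{A\in[-1,1]^{k\times N}}\mathrm{opt}_{\varepsilon,\delta}\asymp\frac{\sqrt{k\min\{k,\log N,\ell\}}}{\varepsilon}.$$

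**(c) Many running counters.** Suppose each record adds a vector in $\{\pm1\}^d$ to $d$ counters at one of $T$ times, with any number of records per time. All $dT$ running totals are released. If $d\ge\min\{\log T,\ell\}$, then
$$\mathrm{opt}_{\varepsilon,\delta}\asymp\frac{\sqrt{d\min\{d,\ell\}}\ \log^{3/2}(2T)}{\varepsilon}.$$

**(d) Euclidean sensitivity.** For $\delta>0$, any number of queries with joint $\ell_2$-sensitivity one can be answered with error $O(\ell/\varepsilon)$, with probability one.

**(e) Moment tensors.** Fix $q\ge2$. For $x_1,\dots,x_n$ in the Euclidean unit ball of $\mathbb R^d$, let $\theta$ be the projective norm of $\frac1n\sum_i x_i^{\otimes q}$, and let $\alpha=d/(\varepsilon n)$. This tensor has an estimator that is pure $\varepsilon$-DP under replacement of a record and, with probability $0.99$, has error

- $O_q(\min\{\alpha,\theta\})$ in injective norm,
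- $O_q(\min\{d^{(q-1)/2}\alpha,\sqrt{\alpha\theta},\theta\})$ in Frobenius norm,
- $O_q(\min\{d^{q-1}\alpha,\theta\})$ in projective norm.

Part (a) answers the question of [GKM21]. Error $O(\sqrt{k\log(1/\delta)}/\varepsilon)$ is achievable with probability one whenever $2^{-O(k)}\le\delta\le1/2$; for $\delta>\varepsilon/400$, use the mechanism for $\varepsilon/400$. For fixed $\varepsilon$, it is not achievable when $\log(1/\delta)/k\to\infty$.

Part (b) avoids the union bound for all universe sizes $N\ge2k^2$, including under pure DP.

Part (c) gives pure-DP error $\Theta(d\log^{3/2}T/\varepsilon)$ for $d\ge\log T$. The binary tree mechanism, which is optimal for one counter, gives $d\log^2T/\varepsilon$ when its nodes use the pure noise of [SU16]. Our noise is independent of the data, so it can be drawn in advance and added online.

Part (e) matches all three lower bounds of [dONM26, Theorem 1.6], where a matching upper bound is left open.

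### Ideas and their sources

A small Cheeger constant gives a set whose volume grows slowly for one small step. Privacy needs slow growth at all distances. Plünnecke's inequality from additive combinatorics supplies this implication, and we adapt Petridis's proof of it [Pet12].

For the lower bound, we first reduce to additive noise, as in [BDKT12]. An infinite convolution then turns privacy under discrete shifts into a bound on derivatives, at constant cost in every norm.

Related isoperimetric quantities appear in work on random partitions [Nao24] and vector balancing [GFL26].

## 2. Preliminaries

For $\tau>0$, linear programming duality gives
$$h_{K_\tau(\mu)}(\theta)=\min_{s\ge0}\Big[s+\frac1\tau\sum_i\mu_i\big(|\langle a_i,\theta\rangle|-s\big)_+\Big].\tag{1}$$
For $0<\tau\le\tau'\le1$ we have $K_{\tau'}(\mu)\subset K_\tau(\mu)\subset(\tau'/\tau)K_{\tau'}(\mu)$. Also, $K_\tau(\mu)=K$ if $\mu$ is uniform and $\tau\le1/N$. Hence
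$$H_{\tau'}\le H_\tau\le(\tau'/\tau)H_{\tau'},\qquad H_\tau=H_0\ \text{ for }\tau\le1/N.\tag{2}$$

A line $t\mapsto z+ta_i$ meets $B$ in an interval of length at most $2/\|a_i\|$. So $\int|\partial_{a_i}f|\ge\|a_i\|\int f$ whenever $f\ge 0$ vanishes outside $B$. Taking $\mu$ to be a point mass gives
$$H_\tau\ge\Delta.\tag{3}$$

Replacing $B$ by $RB$ divides the Cheeger constant by $R$.

Call a function $\Phi$ on a lattice *submodular* if $\Phi(x\vee y)+\Phi(x\wedge y)\le\Phi(x)+\Phi(y)$. Call $x$ *tight* if $\Phi(x')\ge\Phi(x)$ for all $x'\le x$. These definitions give the form of Petridis's argument that we need:
$$x\text{ tight}\quad\Longrightarrow\quad\Phi(y\vee x)\le\Phi(y)\ \text{ for all }y.\tag{4}$$

We write $T_v\nu$ for the translate of a measure $\nu$ by $v$.

## 3. Purification: proof of Theorem 2

Let $S=\{\pm a_i\}$, $\eta=2N\delta$, $\kappa=(e^\gamma-1)/2$ and $\lambda=1+\kappa$. We prove the bound $2\eta/\kappa$, which is at most $8N\delta/\gamma$. We may assume $\eta<\kappa$, since otherwise any purely private noise will do.

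On the lattice of finite positive measures, define
$$U\nu=\nu\vee\bigvee_{v\in S}e^{-\varepsilon}T_v\nu,\qquad \Phi(\nu)=\operatorname{mass}(U\nu)-\lambda\operatorname{mass}(\nu).$$
We have $U(\nu\vee\nu')=U\nu\vee U\nu'$ and $U(\nu\wedge\nu')\le U\nu\wedge U\nu'$. So $\Phi$ is submodular. It is also positively homogeneous and translation invariant. Privacy gives $\operatorname{mass}(UP)\le1+\eta$, and therefore $\Phi(P)\le\eta-\kappa$.

Let $Q$ minimize $\Phi$ over $0\le Q\le P$. A minimizer exists because $f\mapsto\Phi(fP)$ is convex and norm-continuous on the weakly compact set $\{0\le f\le1\}\subset L^2(P)$.

The measure $Q$ is tight, and so is every positive multiple of a translate of $Q$. Since $U^jQ$ is the join of $Q$ and finitely many such measures, (4) gives
$$\Phi(U^jQ)\le\Phi(Q)\le\eta-\kappa.$$
With $m_j=\operatorname{mass}(U^jQ)$, this says $m_{j+1}-1\le\lambda(m_j-1)+\eta$. Since $m_0\le m_1$ and $m_0\le1$, it follows that
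$$m_0\ge1-\eta/\kappa,\qquad m_j\le1+(\lambda^j-1)\eta/\kappa.$$

Set $Q'=(1-e^{-\gamma})\sum_{j\ge0}e^{-\gamma j}U^jQ$, so that $Q'\ge Q$. Because $1-\lambda e^{-\gamma}=(1-e^{-\gamma})/2$, we have $\operatorname{mass}(Q')\le1+\eta/\kappa$. Because $T_vU^jQ\le e^\varepsilon U^{j+1}Q$, we have $T_vQ'\le e^{\varepsilon+\gamma}Q'$ for all $v\in S$.

Let $P'$ be $Q'$ normalized to mass one. It is $(\varepsilon+\gamma,0)$-private. Both $P$ and $P'$ dominate $Q/(1+\eta/\kappa)$, which has mass at least $1-2\eta/\kappa$. ∎

## 4. The upper bounds in Theorem 1

**Lemma 5.** Let $L$ be a symmetric convex body with nonempty interior, and let $0<\varepsilon\le1$. Suppose a Lipschitz function $f\ge0$ vanishes outside $RB$ and satisfies $\int h_L(\nabla f)<\frac\varepsilon2\int f$. Then some compact $X\subset RB$ of positive volume satisfies
$$\operatorname{vol}(X+sL)\le2e^{\varepsilon s/2}\operatorname{vol}X\qquad\text{for all }s\ge0.$$

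*Proof.* Let $f_t(z)=\max_{v\in tL}f(z-v)$. As $t\downarrow0$, the quotient $(f_t-f)/t$ tends to $h_L(\nabla f)$ almost everywhere. By dominated convergence, there is $t\in(0,1]$ with $\int f_t<\lambda\int f$, where $\lambda=1+\varepsilon t/2$.

For $r>0$ we have $\{f_t\ge r\}=\{f\ge r\}+tL$. Integrating over $r$ shows that some compact level set $E\subset RB$ has $\operatorname{vol}(E+tL)<\lambda\operatorname{vol}E$.

Let $O$ be the interior of $tL$. On compact sets, define
$$\Phi(Y)=\operatorname{vol}(Y+O)-\lambda\operatorname{vol}Y.$$
This function is submodular and translation invariant. It is also lower semicontinuous in the Hausdorff metric. Indeed, if $Y_j\to Y$, then every point of $Y+O$ eventually lies in $Y_j+O$, and $\limsup\operatorname{vol}Y_j\le\operatorname{vol}Y$.

By compactness, $\Phi$ has a minimizer $X$ among compact subsets of $RB$. We have $\Phi(X)\le\Phi(E)<0$, so $\operatorname{vol}X>0$.

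All translates of $X$ are tight. By (4), every finite set $D$ satisfies
$$\operatorname{vol}(X+D+O)\le\lambda\operatorname{vol}(X+D).$$
Letting $D$ increase to a dense subset of $jO$ gives $\operatorname{vol}(X+(j+1)O)\le\lambda\operatorname{vol}(X+jO)$. Thus $\operatorname{vol}(X+jO)\le\lambda^j\operatorname{vol}X$. For $j=\lfloor s/t\rfloor+1$, we have $sL\subset jO$ and $\lambda^j\le e^{\varepsilon(s+t)/2}\le2e^{\varepsilon s/2}$. ∎

**The noise for a fixed $\mu$.** Put $\tau=\delta/(14\varepsilon)$ and $R=4H_\tau/\varepsilon$. For small enough $\eta\in(0,\Delta]$, the body $L=K_\tau(\mu)+\eta B$ satisfies the hypothesis of Lemma 5. Take $X$ from that lemma and define
$$u(z)=\min\{s\ge0:z\in X+sL\},\qquad \rho_\mu(z)=\frac1\Lambda\big(e^{-\varepsilon u(z)}-\tau^2\big)_+,$$
where $\Lambda\ge\frac34\operatorname{vol}X$ is the normalizing constant. For $Z\sim\rho_\mu$,
$$\Pr[u(Z)>s]\le\frac1\Lambda\int_s^\infty\varepsilon e^{-\varepsilon r}\operatorname{vol}(X+rL)\,dr\le6e^{-\varepsilon s/2}.$$
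Since $L\subset2\Delta B$, we have $\|z\|\le R+2\Delta u(z)$. By (2) and (3),
$$\mathbb E\|Z\|\lesssim H_{\delta/\varepsilon}/\varepsilon.$$

If $\delta=0$, then $L\supset K$. So $u$ changes by at most one under shifts in $K$, and $\rho_\mu$ is purely private for $K$. This finishes the pure case.

Now assume $\delta>0$, and let $s_0=(2/\varepsilon)\log(1/\tau)$. Then $u(Z)\le s_0$ always, so
$$\|Z\|\lesssim(H_{\delta/\varepsilon}+\Delta\ell)/\varepsilon\quad\text{with probability one.}$$

**Privacy on average over $\mu$.** Define
$$b(v,\rho)=\int(|\partial_v\rho|-\varepsilon\rho)_+.$$
This is convex in each argument and even in $v$. Let $\rho_0=\tau^2\mathbf 1_{\{u\le s_0\}}/\Lambda$. Lemma 5 gives $\int\rho_0\le3\tau$.

Since $h_L(\nabla u)\le1$ almost everywhere, we have $h_{K_\tau(\mu)}(\nabla\rho_\mu)\le\varepsilon(\rho_\mu+\rho_0)$. At the minimizing $s$ in (1), each of the two terms is at most this quantity. Therefore
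$$\sum_i\mu_i\big(|\partial_{a_i}\rho_\mu|-\varepsilon\rho_\mu\big)_+\le\tau\varepsilon(\rho_\mu+\rho_0)+\varepsilon\rho_0 .$$
Integrating gives
$$\sum_i\mu_i\,b(a_i,\rho_\mu)\le6\tau\varepsilon.\tag{5}$$

**Privacy for every shift.** Consider the convex hull of the vectors $(b(a_i,\rho_\mu))_{i\le N}$ as $\mu$ varies. It contains a point whose coordinates are all below $7\tau\varepsilon$. Otherwise, separation would give a probability vector $\mu$ whose inner product with every point of the hull is at least $7\tau\varepsilon$, contradicting (5).

By convexity, some finite mixture $\rho$ of the densities $\rho_\mu$ has $b(v,\rho)\le7\tau\varepsilon$ for every $v\in K$. The mixture inherits both error bounds.

For $v\in K$ and Borel $E$, the function $p(t)=\int_E\rho(z+tv)\,dz$ is absolutely continuous and satisfies $p'\le\varepsilon p+7\tau\varepsilon$. Hence
$$p(1)\le e^\varepsilon p(0)+7\tau(e^\varepsilon-1)\le e^\varepsilon p(0)+\delta.$$
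So $\rho$ is $(\varepsilon,\delta)$-private for $K$. ∎

## 5. The lower bounds in Theorem 1

In this section $\tau=400\delta/\varepsilon\in[0,1]$.

### Reduction to additive noise

**Lemma 6.** Let $n\ge C_0N/\varepsilon$ with $C_0\ge2$. Suppose $M$ is $(\varepsilon,\delta)$-DP with expected error at most $R$ on datasets of size at most $n$. Then some noise $Z$ is $(3\varepsilon,4\delta)$-private for the columns of $A$ and satisfies
$$\mathbb E\|Z\|\le2R+\Delta/(C_0\varepsilon).$$

*Proof.* Let $\pi$ keep the first $n$ records of a dataset in sorted order. It maps neighbors to datasets at distance at most two, so $M\circ\pi$ is $(2\varepsilon,4\delta)$-DP.

Draw $\xi\in\mathbb Z^N$ with probability proportional to $e^{-\varepsilon\|\xi\|_1}$, and let $\xi^\pm$ be its positive and negative parts. Using independent runs of $M$, set
$$Z=M(\pi\xi^+)-M(\pi\xi^-)-A\xi.$$

For $x\in\mathbb Z^N$, we can generate $Ax+Z$ in two steps. First release $y=x-\xi$, which is $(\varepsilon,0)$-DP. Then release
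$$Ay+M(\pi(x-y)^+)-M(\pi(x-y)^-).$$
For fixed $y$, a unit change in $x$ changes only one of $(x-y)^\pm$, by one record. By composition, $x\mapsto Ax+Z$ is $(3\varepsilon,4\delta)$-DP.

The triangle inequality gives $\mathbb E\|Z\|\le2R+\Delta\,\mathbb E(\|\xi\|_1-n)_+$. The variable $\|\xi\|_1$ has mean at most $N/\varepsilon$ and variance at most $2N/\varepsilon^2$. Using $(w-a)_+\le w^2/(4a)$ for $a>0$, we get
$$\mathbb E(\|\xi\|_1-n)_+\le\frac{2N/\varepsilon^2}{4(C_0-1)N/\varepsilon}\le\frac1{C_0\varepsilon}.\qquad∎$$

### From shifts to derivatives

The noise $Z$ may be discrete. Smoothing it separately along each column would lose a factor depending on $N$. We instead smooth it with rescaled copies of itself.

**Lemma 7.** Let $Z$ be $(3\varepsilon,4\delta)$-private for the columns, with $\mathbb E\|Z\|<\infty$. There is a random vector $W$ with a smooth density $\rho$ such that $\mathbb E\|W\|\le53\,\mathbb E\|Z\|$ and, for a universal $C_1$,
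$$\int\big(|\partial_{a_i}\rho|-C_1\varepsilon\rho\big)_+\le C_1\varepsilon\tau\qquad\text{for all }i.\tag{6}$$

*Proof.* Take independent copies $Z_{j,m}$ of $Z$ and an independent nondegenerate Gaussian $G$ with $\mathbb E\|G\|\le\mathbb E\|Z\|$. Set
$$W=G+\sum_{j\ge0}2^{-j}\sum_{m=1}^{24j+2}Z_{j,m}.$$
Since $\sum_j2^{-j}(24j+2)=52$, the series converges and the bound on $\mathbb E\|W\|$ holds. Let $\omega$ be the law of $W$ and $\rho$ its density.

*A norm on measures.* For a signed measure $\sigma$ and a probability measure $P$, define
$$[\sigma]_P=\inf\{a+b:\ a,b\ge0,\ |\sigma|\le aP+\nu\text{ for some }\nu\ge0\text{ of mass at most }\tau b\}.$$
This is homogeneous and subadditive in $\sigma$, and $[P]_P\le1$. Expanding a convolution and using $\tau\le1$ gives
$$[\sigma*\sigma']_{P*P'}\le[\sigma]_P\,[\sigma']_{P'}.\tag{7}$$

*One scale.* Fix a column $v$. Let $P_j$ be the law of $2^{-j}Z$, and let $T_j$ denote translation by $2^{-j}v$. Put
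$$c=\cosh3\varepsilon,\qquad s=\sinh3\varepsilon+\varepsilon/50.$$
Privacy places $T_j^{\pm1}P_j$ between $e^{-3\varepsilon}P_j$ and $e^{3\varepsilon}P_j$, up to errors of total mass at most $8\delta=\tau\varepsilon/50$. Hence $[(T_j^{\pm1}-c)P_j]_{P_j}\le s$.

Define the commuting operators and constants
$$Y_j=\frac{T_j+T_j^{-1}}2,\qquad D_j=Y_j-1,\qquad X_j=\frac{c-Y_j}{1+c},\qquad \kappa=s+c-1,\qquad r=\frac s{1+c}.$$
Then
$$[(T_j-1)P_j]_{P_j}\le\kappa,\qquad[D_jP_j]_{P_j}\le\kappa,\qquad[X_jP_j]_{P_j}\le r.$$
Since $\varepsilon\le1$, we have $\kappa\lesssim\varepsilon$, $\ c-s\ge e^{-3}-\frac1{50}>\frac1{40}$, and $r\le\frac{11}{12}$.

*Second differences.* From $Y_{j-1}=2Y_j^2-1$ we get $D_{j-1}=2(1+c)D_j(1-X_j)$. Therefore
$$D_j=\frac{D_{j-1}}{2(1+c)}\sum_{m=0}^{24j-1}X_j^m+D_jX_j^{24j}.$$
Let $\omega_0=P_0$, $\ \omega_j=\omega_{j-1}*P_j^{*(24j+1)}$, and $\beta_j=2^j[D_j\omega_j]_{\omega_j}$. Apply the last identity to $\omega_j$. Let $D_{j-1}$ act on $\omega_{j-1}$, and let each factor $X_j$ or $D_j$ act on its own copy of $P_j$. By (7),
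$$\beta_j\le\frac{\beta_{j-1}}{(1+c)(1-r)}+\kappa2^jr^{24j}\le\frac{40}{41}\beta_{j-1}+\kappa\Big(\frac2{e^2}\Big)^j.$$
As $\beta_0\le\kappa$, it follows that $\sum_j\beta_j\lesssim\varepsilon$.

*First differences.* We telescope as in Marchaud's inequality from approximation theory. The identity $T_{j-1}-1=2(T_j-1)+2T_jD_j$ gives
$$2^m(T_m-1)=(T_0-1)-\sum_{j=1}^m2^jT_jD_j.$$
For each $j$, the measure $\omega_j*P_j$ is a convolution factor of $\omega$. Let $D_j$ act on $\omega_j$ and $T_j$ on $P_j$. For a suitable universal $C_1$ and all $m$, we get
$$[2^m(T_m-1)\omega]_\omega\le\kappa+(1+\kappa)\sum_j\beta_j<C_1\varepsilon.$$
This implies
$$\int\Big(2^m\big|\rho(z-2^{-m}v)-\rho(z)\big|-C_1\varepsilon\rho(z)\Big)_+dz\le C_1\varepsilon\tau.$$
Fatou's lemma, as $m\to\infty$, gives (6). ∎

### Completing the proof

Let $M$ have expected error at most $R$, and apply Lemmas 6 and 7. Fix $\mu$ and let $L=K_\tau(\mu)$. Taking $s=C_1\varepsilon\rho(z)$ in (1) and using (6) gives
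$$\int h_L(\nabla\rho)\le2C_1\varepsilon.$$
For $\tau=0$, this follows directly from (6).

Put $r=10\,\mathbb E\|W\|$, $\ \chi(z)=\min\{1,(2-\|z\|/r)_+\}$ and $f=\chi\rho$. Then $f$ vanishes outside $2rB$, and $\int f\ge0.9$ by Markov's inequality. Since $L\subset\Delta B$,
$$\int h_L(\nabla f)\le2C_1\varepsilon+\frac\Delta r\Pr[\|W\|>r]\le2C_1\varepsilon+\frac{\Delta}{10r}.$$
Rescaling gives $\mathrm{Ch}(L)\le5C_1\varepsilon r+\Delta/4$. Now take the supremum over $\mu$ and use Lemmas 6 and 7 to bound $r$. For a universal $C_2$,
$$H_\tau\le C_2\big(\varepsilon R+\Delta/C_0\big)+\Delta/4.$$
Choose $C_0\ge4C_2$. By (3), the terms containing $\Delta$ total at most $H_\tau/2$. Therefore $R\gtrsim H_\tau/\varepsilon$, and (2) gives $R\gtrsim H_{\delta/\varepsilon}/\varepsilon$.

Finally, suppose the error is at most $R$ with probability one on all datasets. Choose $i$ with $\|a_i\|=\Delta$, and let $m=\lfloor2R/\Delta\rfloor+1$. The event $\{\|M(x)\|\le R\}$ has probability one at $x=0$ and zero at $x=me_i$. Group privacy gives
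$$1\le\delta\,\frac{e^{m\varepsilon}-1}{e^\varepsilon-1}\le\frac\delta\varepsilon e^{m\varepsilon}.$$
Thus $m\ge\ell/\varepsilon\ge5$, and so $R\gtrsim\Delta\ell/\varepsilon$. This proves Theorem 1. ∎

## 6. Changing $\delta$: proof of Corollary 3

We show that
$$H_{\tau^j}\lesssim jH_\tau\qquad\text{for }0<\tau\le1/400\text{ and integers }j\ge1.\tag{8}$$

By Theorem 1, there is a $(1/4,\tau/4)$-private noise $P$ with expected norm $O(H_\tau)$. For $v=\pm a_i$, write $P=G+F$, where $G,F\ge0$, $\ T_vG\le e^{1/4}P$ and $\operatorname{mass}(F)\le\tau/4$. Expand
$$P^{*2j}=\sum_{m=0}^{2j}\binom{2j}{m}G^{*m}*F^{*(2j-m)}.$$
The terms with $m<j$ have total mass at most $4^j(\tau/4)^j=\tau^j$.

In each remaining term, apply $T_v$ to one factor $G$, and use $\binom{2j}{m}\le2\binom{2j-1}{m-1}$. The translated terms then sum to at most $2e^{1/4}P^{*2j}\le eP^{*2j}$.

So $P^{*2j}$ is $(1,\tau^j)$-private, with expected norm $O(jH_\tau)$. The lower bound of Theorem 1 now gives (8).

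For Corollary 3, take $\tau=\delta/\varepsilon$ and the least $j\ge1$ with $\tau^j\le1/N$. Then apply (2) and Theorem 1. ∎

## 7. Explicit purification of log-concave noise

For log-concave noise, purification has a closed form. It is a Lipschitz envelope, of the kind that [Fit26] applies to multiplicative-weights transcripts. For Gaussian $g$, the mass estimate below is McMullen's inequality for the Wills functional [McM91].

**Proposition 8.** Let $g$ be a Gaussian density or a compactly supported $C^1$ log-concave density. Let $L$ be symmetric, compact and convex, with $\int h_L(\nabla g)\le\varepsilon/4$. Let $\rho$ be the density proportional to
$$\hat g(z)=\sup_{s\ge0,\ v\in sL}e^{-\varepsilon s}g(z-v).$$
Then $\rho$ is log-concave and $(\varepsilon,0)$-private for $L$. Moreover, $\mathbb E_\rho\|Z\|\lesssim\mathbb E_g\|Z\|$ for every norm.

*Proof.* Privacy and log-concavity follow from the formula. Let $g_s(z)=\max_{v\in sL}g(z-v)$. This function is jointly log-concave in $(s,z)$. By Prékopa's theorem, marginals of log-concave functions are log-concave, so $m(s)=\int g_s$ is log-concave.

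We have $m(0)=1$, and $m'(0+)=\int h_L(\nabla g)$ by dominated convergence. Hence $m(s)\le e^{\varepsilon s/4}$. Since $g_s$ increases with $s$,
$$\hat g\le\int_0^\infty\varepsilon e^{-\varepsilon s}g_s\,ds.$$
Thus $\int\hat g\le4/3$, and $\rho\ge\frac34g$.

By Markov's inequality, the ball of radius $10\,\mathbb E_g\|Z\|$ therefore has $\rho$-measure at least $2/3$. Borell's lemma states that if a symmetric convex set $E$ has log-concave probability at least $2/3$, then the complement of $tE$ has probability at most $2^{-t/2}$ for $t\ge1$. Integrating this tail finishes the proof. ∎

For $L=K$, evaluating the density is the convex program
$$-\log\hat g(z)=\min_y\{\varepsilon\|y\|_1-\log g(z-Ay)\}.$$

**Proof of Theorem 4(e).** Let $L$ be $2/n$ times the projective unit ball. It contains every change of the moment tensor between neighbors, and $h_L=\frac2n\|\cdot\|_{\rm inj}$.

A standard Gaussian tensor has expected injective norm $O_q(\sqrt d)$, by a net argument. So Proposition 8 applies to a Gaussian with standard deviation $O_q(\sqrt d/(\varepsilon n))$ per entry. It yields pure noise whose injective norm is at most $C_q\alpha$ with probability $0.99$.

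Output a tensor of least projective norm within injective distance $C_q\alpha$ of the noisy answer. On the good event the true tensor is feasible. The error $E$ then satisfies $\|E\|_{\rm inj}\le2C_q\alpha$ and $\|E\|_{\rm proj}\le2\theta$. All the stated bounds follow from
$$\|E\|_{\rm inj}\le\|E\|_F\le\|E\|_{\rm proj},\qquad\|E\|_F^2\le\|E\|_{\rm inj}\|E\|_{\rm proj},$$
$$\|E\|_F\le d^{(q-1)/2}\|E\|_{\rm inj},\qquad\|E\|_{\rm proj}\le d^{q-1}\|E\|_{\rm inj}.$$
The last two inequalities hold because each of the $d^{q-1}$ fibers of $E$ has Euclidean length at most $\|E\|_{\rm inj}$. ∎

## 8. Evaluating $H_\tau$: proof of Theorem 4(a)–(d)

In this section $B$ is the cube. For running counters, let $v_t\in\mathbb R^T$ be the indicator of $\{t,\dots,T\}$. The columns of the workload are $b\otimes v_t$ for $b\in\{\pm1\}^d$, so $N=2^dT$.

### Upper bounds from test functions

Suppose a random vector $\Theta$ satisfies $\mathbb Ee^{t\langle a_i,\Theta\rangle}\le e^{t^2\sigma^2/2}$ for all $i$ and $t$. Taking $s=\sigma\sqrt{2\log(2/\tau)}$ in (1) gives
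$$\mathbb E\,h_{K_\tau(\mu)}(\Theta)\lesssim\sigma\sqrt{\log(2/\tau)}.\tag{9}$$
We apply this to the score $\Theta=\nabla\log f$ of a density $f$, using $\int h_L(\nabla f)=\mathbb E_f\,h_L(\Theta)$.

*Bounded entries.* Take the density $f(z)=\prod_j\cos^2(\pi z_j/2)$ on the cube, familiar from [KORW08, AK09]. The coordinates of its score are independent and symmetric, with $\mathbb E\Theta_j^2=\pi^2$.

Condition on their absolute values. If $A$ has entries in $[-1,1]$, then (9) applies with $\sigma=\|\Theta\|_2$, whose mean is at most $\pi\sqrt k$. So $H_\tau\lesssim\sqrt{k\log(2/\tau)}$.

Also $K\subset B$, and the test function $(1-\|z\|_\infty)_+$ gives $\mathrm{Ch}(B)\le k+1$. Together with (2),
$$H_\tau\lesssim\sqrt{k\min\{k,\ \log2N,\ \log(2/\tau)\}}.\tag{10}$$

*Part (d).* Choose finitely many columns of Euclidean length $2$ whose convex hull contains the Euclidean unit ball. We have $h_{K_1(\mu)}(\Theta)=\sum_i\mu_i|\langle a_i,\Theta\rangle|$, so the same density $f$ gives $H_1\le2\pi$. By (2) and (8), $H_{\delta/\varepsilon}\lesssim\ell$. Since $\Delta\le2$, Theorem 1 proves (d).

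*Counters.* The binary tree factors the prefix-sum matrix as $UV$, where the columns of $V$ have length at most one and the rows of $U$ have length $O(\log2T)$. Let $G$ be a centered Gaussian with covariance $\Sigma=UU^{\mathsf T}$ and density $g$. Then
$$v_t^{\mathsf T}\Sigma^{-1}v_t\le1,\qquad r:=\max\{1,\,4\,\mathbb E\|G\|_\infty\}\lesssim\log^{3/2}(2T).$$

Let $\chi(z)=(1-\|z\|_\infty/r)_+$, and let $f_1$ be the density proportional to $g\chi^2$. By Jensen's inequality, $\int g\chi^2>1/2$. The score of $f_1$ is the sum of two odd functions:

- The first is $-\Sigma^{-1}z$. Its inner product with $v_t$ is $O(1)$-subgaussian, because $f_1\le2g$.
- The second is $2\nabla\chi/\chi$. Its inner product with any $v_t$ is at most $\zeta=2/(r\chi)$ in absolute value, and $\mathbb E\zeta^2\le8$.

Draw $z^1,\dots,z^d$ independently from $f_1$, and apply (9) to the two parts of the score separately. For the first part, $\sigma\lesssim\sqrt d$. For the second, condition on each $z^j$ up to sign, and take $\sigma^2=\sum_j\zeta(z^j)^2$, whose mean is at most $8d$. The product density is supported in $rB$. Rescaling and using (2), we get
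$$H_\tau\lesssim\sqrt{d\min\{\log(2/\tau),\ d+\log T\}}\ \log^{3/2}(2T).\tag{11}$$

### Lower bounds from vector fields

Suppose $V:B\to K_\tau(\mu)$ is Lipschitz and $\operatorname{div}V\ge\kappa$ almost everywhere. Then $H_\tau\ge\kappa$, because every test function $f$ satisfies
$$\kappa\int f\le\int f\operatorname{div}V=-\int\langle V,\nabla f\rangle\le\int h_{K_\tau(\mu)}(\nabla f).$$

**Lemma 9.** Let $p$ be an integer with $1\le p\le d$ and $\tau2^p\le1$. For the running-counter workload,
$$H_\tau\gtrsim\sqrt{pd}\,\log^{3/2}(2T).$$
For $T=1$, this holds already for a subworkload with at most $d2^p$ columns.

*Proof.* Let $\varphi$ denote clipping to $[-1,1]$.

*One counter.* We construct an integer $m\asymp\log2T$, a random time $t$, and piecewise linear functions $F_t$ such that, for almost every $z\in[-1,1]^T$,
$$\mathbb E_tF_t(z)^2\le m,\qquad0\le\partial_{v_t}F_t(z)\le\frac{m^2}{64},\qquad\mathbb E_t\,\partial_{v_t}F_t(z)\ge\frac3{16}\cdot\frac{m^2}{64}.\tag{12}$$
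For $T<4$, take $m=t=1$ and $F_1(z)=z_1/64$.

For $T\ge4$, we use the midrange probes of [HL26], which build on the range recursion of [BDL26]. Let $m=\lfloor\log_4T\rfloor$, and let $t$ be uniform on $[4^m]$. Build the complete four-ary tree of intervals on $[4^m]$.

For a node $u$, let $\operatorname{osc}(u)$ be the maximum minus the minimum of $z$ on $u$, and let $\operatorname{mid}(u)$ be their average. If $u$ has children $u_1,\dots,u_4$ in time order, put $D_u=\operatorname{mid}(u_3)-\operatorname{mid}(u_1)$. Then
$$\operatorname{osc}(u)\ge\frac{\operatorname{osc}(u_1)+\operatorname{osc}(u_3)}2+|D_u|,\qquad\operatorname{osc}(u)\ge\frac{\operatorname{osc}(u_2)+\operatorname{osc}(u_4)}2.$$
Average these inequalities and telescope down the tree. Since the root has oscillation at most $2$, we get $\mathbb E_t\sum_{u\ni t}|D_u|\le4$, where the sum is over internal nodes.

Define
$$F_t(z)=\sum_{u\ni t}\big(\mathbf 1_{t\in u_2}-\mathbf 1_{t\in u_4}\big)\,\varphi(mD_u/64).$$
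The $m$ summands are martingale differences bounded by one, so $\mathbb E_tF_t^2\le m$.

The derivative $\partial_{v_t}D_u$ equals one if $t\in u_2$ and zero if $t\in u_4$. Hence $\partial_{v_t}F_t$ is $m/64$ times the number of nodes $u$ with $t\in u_2$ and $|D_u|<64/m$. This number is at most $m$, and its mean is at least $m/4-m/16$. This proves (12).

*Many counters.* Let $q$ be the largest power of two with $pq\le d$. Index $pq$ of the counters by $(i,j)\in[p]\times[q]$. Independently draw $t$ as above, uniform signs $s_1,\dots,s_p$, and a uniform row $r$ of a $q\times q$ Hadamard matrix. Set $b_{ij}=s_ir_j$, and set the other entries of $b$ to one.

Let $a=b\otimes v_t$, and let $\mu$ be its law. For $T=1$, it is supported on at most $d2^p$ columns. Define
$$Y_i(z)=\frac1{4\sqrt{qm}}\sum_jb_{ij}F_t(z^{ij}),\qquad w(z)=\prod_{i=1}^p\big(1+\varphi(Y_i(z))\big),\qquad V(z)=\mathbb E[w(z)\,a].$$
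Given $t$ and $r$, the factors of $w$ are independent and have mean one. So $\mathbb Ew=1$ and $0\le w\le2^p$. It follows that $V(z)\in K_\tau(\mu)$.

Orthogonality of the Hadamard columns and (12) give $\mathbb EY_i^2\le1/16$. Thus $\Pr[|Y_i|\ge1]\le1/16$. We have $\operatorname{div}V=\mathbb E\,\partial_aw$. Apply the product rule, average out the undifferentiated factors, and use $b_{ij}^2=1$ together with (12):
$$\operatorname{div}V\ge\frac1{4\sqrt{qm}}\sum_{i,j}\mathbb E\big[\mathbf 1_{|Y_i|<1}\,\partial_{v_t}F_t(z^{ij})\big]\ge\frac{pq}{4\sqrt{qm}}\Big(\frac3{16}-\frac1{16}\Big)\frac{m^2}{64}.$$
Since $pq>d/2$, this is $\gtrsim\sqrt{pd}\,m^{3/2}$. ∎

### Finishing Theorem 4

Take $\tau=\delta/\varepsilon$ and apply Theorem 1 in each case.

For (c), combine (11) with Lemma 9 for $p=\lfloor\min\{d,\log_2(1/\tau)\}\rfloor$. The two bounds match when $d\ge\min\{\log T,\ell\}$.

For (b), the upper bound is (10). For the lower bound, use Lemma 9 with $T=1$, $d=k$ and
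$$p=\lfloor\min\{k,\ \log_2(N/k),\ \log_2(1/\tau)\}\rfloor,$$
and pad the workload with zero columns. The assumption $N\ge2k^2$ gives $\log(N/k)\asymp\log N$.

For (a), let the columns be all $2^k$ sign vectors. Then $K$ is the cube, so the noise of Theorem 1 is private for any $k$ queries of sensitivity one. We have $\Delta=1$, and $H_\tau\asymp\sqrt{k\min\{k,\ell\}}$ by (10) and Lemma 9. Therefore $H_\tau+\Delta\ell\asymp\sqrt{k\ell}+\ell$. ∎

## 9. Limitations

The upper bounds hold for every dataset size, but the lower bound of Theorem 1 is proved only for $n\ge C_0N/\varepsilon$. Small datasets can allow smaller error. We do not know whether Corollary 3 holds at every $n$.

We also do not give a polynomial-time algorithm for computing $H_\tau$, or for sampling the optimal noise of a general workload. The estimator in Theorem 4(e) is likewise information-theoretic.
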